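\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Sf}{\mathfrak{S}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
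\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Branched covers of homogeneous spaces]{Branched covers of homogeneous spaces: decompositions and ampleness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Debarre's conjecture that the vector bundle attached to a branched cover of a rational homogeneous space of Picard number one is ample. In higher Picard number we decompose this bundle into pullbacks of ample bundles from smaller homogeneous spaces and compute the ranks of the summands.

We also characterize the covers of an arbitrary homogeneous projective variety whose bundle is ample, and we deduce a Barth--Lefschetz theorem.
\end{abstract}
\maketitle

\section{Introduction}
Branched covers of small degree tend to resemble their base. The usual way to make this precise goes through a vector bundle. Let $f\colon X\to Y$ be a \emph{cover}, by which we mean a finite surjective morphism of degree $d\geq 2$ between smooth irreducible complex projective varieties. The trace gives a splitting
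\[f_*\OO_X\cong \OO_Y\oplus \EE_f^\vee,\]
where $\EE_f$ is a vector bundle of rank $d-1$. For $Y=\PP^n$, Lazarsfeld \cite{La} showed that $\EE_f(-1)$ is globally generated. He concluded that $X$ and $\PP^n$ have the same cohomology up to degree $n+1-d$.

Debarre conjectured that $\EE_f$ is ample for every rational homogeneous space $Y=G/P$ of Picard number one (see \cite{KM}). Manivel proved this for Grassmannians \cite{Ma}. Lagrangian Grassmannians and quadrics of dimension at most six were treated by Kim and Manivel \cite{Ki,KM}. To my knowledge the conjecture has remained open in general, already for quadrics of large dimension. We prove it in the strong form that Lazarsfeld found for projective space.

\begin{thm}\label{thm:debarre}
Let $Y$ be a rational homogeneous space of Picard number one and let $\OO(1)$ be the ample generator of $\Pic(Y)$. For every cover $f\colon X\to Y$, the bundle $\EE_f(-1)$ is globally generated. In particular, $\EE_f$ is ample.
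\end{thm}

The twist is optimal, since a double cover branched along a smooth member of $|\OO(2)|$ has $\EE_f=\OO(1)$.

Kim and Manivel also raised the question of what happens in higher Picard number \cite{KM}. Ampleness can fail there, because a cover may be pulled back from a smaller homogeneous space. The next theorem accounts for all such failures. Write the rational homogeneous spaces of a semisimple group as $Y_S$, where $S$ is a set of simple roots and $\Pic(Y_S)$ has the fundamental line bundles $\LL_\alpha$ with $\alpha\in S$ as a basis. For $T\subset S$ there is a projection $\pi_T\colon Y_S\to Y_T$.

\begin{thm}\label{thm:dec}
For every cover $f\colon X\to Y_S$ there is a decomposition
\[\EE_f\cong\bigoplus_{\varnothing\neq T\subset S}\pi_T^*\EE_T,\]
where $\EE_T$ is a vector bundle on $Y_T$ such that $\EE_T\otimes\LL_\alpha^{-1}$ is globally generated for every $\alpha\in T$. Each nonzero $\EE_T$ is ample.
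\end{thm}

Theorem \ref{thm:debarre} is the case $|S|=1$. The ranks of the $\EE_T$ can be found by counting the connected components of the fibres of the maps $X\to Y_T$.

A homogeneous projective variety need not be rational. Debarre proved that a cover of a simple abelian variety has ample $\EE_f$ unless it factors through a nontrivial isogeny \cite{De}. Combining our method with the Chen--Jiang decomposition \cite{CJ,PPS} gives a criterion that contains both his theorem and his conjecture.

\begin{thm}\label{thm:criterion}
Let $f\colon X\to Y$ be a cover of a homogeneous projective variety. Then $\EE_f$ is ample if and only if every intermediate normal variety $X\to X'\to Y$, finite of degree greater than one over $Y$, has an ample branch divisor in $Y$.
\end{thm}

The interest of the conjecture lies largely in its consequences for topology. For a cover $f$ of $Y_S$, let $k(f)$ be the maximum of $\dim Y_S-\dim Y_T$ over those $T\subset S$ for which the general fibre of $X\to Y_T$ is disconnected. This number is $0$ in Picard number one.

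\begin{thm}\label{thm:barth}
Let $f\colon X\to Y$ be a cover of degree $d$ of a rational homogeneous space of dimension $n$. Then $f^*\colon H^i(Y;\Z)\to H^i(X;\Z)$ is an isomorphism for $i\leq n+1-d-k(f)$.
\end{thm}

Our strategy has a parallel in Meier's work on modular curves with level structure \cite[Sections 2 and 4]{Me}. To decompose the direct image of the structure sheaf, he pulls it back to an auxiliary space that is a weighted projective line over the ground ring. Over a field it splits there into line bundles. The answer then extends over the whole base, provided that $H^1$ is torsionfree at one critical twist. Our auxiliary space is the full flag variety, which is a bundle of projective lines for each simple root. We control the splitting on the general line, and again everything depends on the torsion in one $H^1$. For modular curves this torsion can be nonzero. For us it vanishes by a theorem of Koll\'ar \cite{Ko}.

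To pass from lines to global generation, we filter the ideal of a point by twists of the canonical sheaves of Schubert varieties. Brion \cite{Br} applied vanishing theorems to such sheaves on \emph{general} translates of Schubert varieties. We need all translates, since the point may lie on the branch divisor. Testing the critical twist on the lines of one simple root is also familiar from Beilinson--Bernstein localization at singular weights. The Hodge-theoretic version of localization due to Davis and Vilonen \cite{DV} suggested Proposition \ref{prop:main}, although we do not use their results.

Section \ref{sec:flag} gives a criterion for global generation on flag varieties, and Section \ref{sec:covers} collects what we need about covers. Theorem \ref{thm:dec} is proved in Section \ref{sec:existence}. In Section \ref{sec:numbers} we compute the ranks of the summands and prove Theorem \ref{thm:criterion}. Section \ref{sec:top} contains the topological applications.

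\subsection*{Conventions}
Varieties are irreducible and defined over $\C$. The projective bundle $\PP(\EE)$ parametrizes one-dimensional quotients. We often use the same symbol for a line bundle and its pullbacks.

\section{Vector bundles on flag varieties}\label{sec:flag}
This section provides a substitute for Castelnuovo--Mumford regularity, in which Schubert varieties take the place of linear subspaces.

Let $G$ be a simply connected semisimple group with Borel subgroup $B$, Weyl group $W$ and set of simple roots $\Delta$. Put $\BB=G/B$. For $\alpha\in\Delta$, the corresponding minimal parabolic subgroup defines a $\PP^1$-bundle $p_\alpha\colon\BB\to\BB_\alpha$. We call its fibres \emph{$\alpha$-lines}. The group $\Pic(\BB)$ has a basis of globally generated line bundles $\LL_\alpha$, where $\LL_\alpha$ has degree $\delta_{\alpha\beta}$ on $\beta$-lines.

For $S\subset\Delta$ set $\LL_S=\bigotimes_{\alpha\in S}\LL_\alpha$, and let $Y_S$ be the image of the morphism defined by $\LL_S$. Thus $Y_\Delta=\BB$, $Y_{\Delta\setminus\{\alpha\}}=\BB_\alpha$, and $Y_\varnothing$ is a point. Every rational homogeneous space arises in this way and is simply connected. The $\LL_\alpha$ with $\alpha\in S$ descend to a basis of $\Pic(Y_S)$. In this basis a line bundle is effective if and only if its exponents are nonnegative, and ample if and only if they are positive. All exponents of $\omega_{Y_S}^{-1}$ are at least $2$. The projections $\pi_T\colon Y_S\to Y_T$ are smooth with connected fibres and satisfy $R\pi_{T*}\OO=\OO$. For $\alpha\in S$, the $\alpha$-lines embed in $Y_S$, and we keep their name there.

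For $w\in W$, let $\Sigma_w\subset\BB$ be the closure of $BwB/B$. Let $\partial\Sigma_w$ be the complement of this cell in $\Sigma_w$, with its reduced structure. The following facts are standard \cite{Ra1,Ra2,BK}.

\begin{thm}\label{thm:schubert}\leavevmode
\begin{enumerate}
\item The variety $\Sigma_w$ is normal and has rational singularities.
\item The ideal sheaf of $\partial\Sigma_w$ in $\Sigma_w$ is isomorphic to $\omega_{\Sigma_w}\otimes\LL_\Delta$.
\item The scheme-theoretic intersection of two reduced unions of Schubert varieties is reduced.
\item For $\alpha\in\Delta$, either $\Sigma_w$ is a union of $\alpha$-lines or $p_\alpha$ maps it birationally onto its image.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:regular}
Let $\VV$ be a vector bundle on $\BB$. Assume that
\[H^i(g\Sigma_w;\,\omega_{g\Sigma_w}\otimes\LL_\Delta\otimes\VV)=0\]
for all $i>0$, $g\in G$ and $w\in W$. Then $\VV$ is globally generated and has no higher cohomology.
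\end{prop}
\begin{proof}
List the elements of $W$ as $w_1,\dots,w_N$ in order of nondecreasing length. Let $\II_j$ be the ideal sheaf of the reduced union $Z_j=\bigcup_{i\leq j}g\Sigma_{w_i}$. Then $\II_1$ is the ideal of the point $gB$ and $\II_N=0$.

Let $j\geq2$ and let $\mathcal J$ be the ideal sheaf of $g\Sigma_{w_j}$. We have $Z_{j-1}\cap g\Sigma_{w_j}=g\,\partial\Sigma_{w_j}$ as sets, and hence as schemes by Theorem \ref{thm:schubert}(3). Part (2) of that theorem gives
\[\II_{j-1}/\II_j=\II_{j-1}/(\II_{j-1}\cap\mathcal J)\cong(\II_{j-1}+\mathcal J)/\mathcal J\cong\omega_{g\Sigma_{w_j}}\otimes\LL_\Delta.\]
By descending induction on $j$, no $\II_j\otimes\VV$ has higher cohomology. The case $j=1$ shows that $\VV$ has no higher cohomology and that its sections span the fibre at $gB$. Since $g$ was arbitrary, $\VV$ is globally generated.
\end{proof}

\section{Background on covers}\label{sec:covers}
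The results of this section are known. We record them in the form in which they will be used.

\subsection{Constituents}
Let $f\colon X\to Y$ be a cover. It is flat, as $X$ and $Y$ are smooth. Let $\tilde f\colon\tilde X\to Y$ be the normalization of $Y$ in a Galois closure of $\C(X)/\C(Y)$. Denote the Galois group by $\Gamma$ and write $X=\tilde X/H$. For a finite-dimensional complex representation $V$ of $\Gamma$ set
\[\FF_V=(\tilde f_*\OO_{\tilde X}\otimes V)^\Gamma.\]
This is additive in $V$, and the permutation representation $\C[\Gamma/H]$ gives $f_*\OO_X$.

\begin{defi}
A \emph{constituent} of $f$ is a nontrivial irreducible summand $V$ of $\C[\Gamma/H]$. We put $\EE_V=\FF_V^\vee$. The \emph{branch divisor} $D_V$ is the reduced sum of those prime divisors of $Y$ whose inertia groups act nontrivially on $V$.
\end{defi}

For a constituent $V$, the sheaf $\FF_V$ is a summand of $f_*\OO_X$ and is therefore locally free. The trivial representation occurs once in $\C[\Gamma/H]$, so
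\begin{equation}\label{eq:const}
\EE_f\cong\bigoplus_V\EE_V,
\end{equation}
where $V$ runs over the constituents with their multiplicities.

If $Y_1\to Y$ is smooth and projective with connected fibres, then $X\times_YY_1\to Y_1$ is a cover with Galois closure $\tilde X\times_YY_1$. It has the same constituents as $f$, and its bundles $\EE_V$ and divisors $D_V$ are obtained by pullback.

\begin{lemma}\label{lem:flat}
Let $V$ be a constituent. Then $\EE_V$ has degree $0$ on every complete curve disjoint from $D_V$. If $Y$ is simply connected, then $D_V\neq0$.
\end{lemma}
\begin{proof}
Let $K\neq\Gamma$ be the kernel of $V$. By purity of the branch locus, $\tilde X/K\to Y$ is \'etale over $Y\setminus D_V$. This proves the second assertion. Over $Y\setminus D_V$, the bundle $\FF_V$ becomes trivial on this finite \'etale cover, which proves the first.
\end{proof}

\subsection{Direct images of canonical sheaves}

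\begin{thm}[{Koll\'ar \cite[Theorem 2.1]{Ko}}]\label{thm:kollar}
Let $h\colon Z\to Z'$ be a surjective morphism of projective varieties, where $Z$ has rational singularities, and let $j\geq0$.
\begin{enumerate}
\item The sheaf $R^jh_*\omega_Z$ is torsionfree.
\item Let $u\colon Z'\to Z''$ be a morphism to a projective variety and let $\MM$ be a $u$-ample line bundle. Then $R^iu_*(R^jh_*\omega_Z\otimes\MM)=0$ for $i>0$.
\end{enumerate}
\end{thm}

Koll\'ar states this for smooth $Z$ and with $Z''$ a point. Rational singularities are handled by passing to a resolution. For general $Z''$, twist $\MM$ by a high power of an ample bundle on $Z''$ and use Serre's theorems in the Leray spectral sequence.

The next result is needed only for Theorem \ref{thm:criterion}.

\begin{thm}[{\cite{CJ}, \cite[Theorem A]{PPS}}]\label{thm:cj}
Let $h\colon Z\to A$ be a morphism from a smooth projective variety to an abelian variety. Then $h_*\omega_Z$ is a finite direct sum of sheaves $q^*\GG\otimes\tau$. Here $q\colon A\to A/A'$ is the quotient by an abelian subvariety, $\GG$ is an ample coherent sheaf and $\tau$ is a torsion line bundle.
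\end{thm}

\section{Constructing the decomposition}\label{sec:existence}
We now prove Theorem \ref{thm:dec}. We begin with the splitting of $\EE_V$ on a general line. Torsionfreeness then gives a vanishing theorem on every translate of every Schubert variety. Finally we descend $\EE_V$ to the space on which it is ample.

\subsection{Working on a general fibre}

\begin{lemma}\label{lem:generic}
Let $V$ be a constituent of a cover of $Y$, and let $Y\to Y'$ be a smooth surjective morphism of projective varieties with connected fibres. Assume that $D_V$ dominates $Y'$. Then a general fibre $C$ satisfies
\[H^0(C;\FF_V|_C\otimes\tau)=0\]
for all torsion line bundles $\tau$ on $C$.
\end{lemma}
\begin{proof}
Call a prime divisor of $\tilde X$ \emph{horizontal} if it dominates $Y'$. The inertia groups of the horizontal divisors generate a normal subgroup $N$ of $\Gamma$. It acts nontrivially on $V$ by assumption, so $V^N=0$ by irreducibility.

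Let $\tilde X\to Y''\to Y'$ be the Stein factorization. For general $C$, the scheme $\tilde C=\tilde X\times_YC$ is reduced, and its connected components are fibres of $\tilde X\to Y''$. A horizontal divisor maps onto the irreducible variety $Y''$ and hence meets each of these components.

Taking $\Gamma$-invariants commutes with base change in characteristic zero. A section of $\FF_V|_C\otimes\tau$ is therefore a $\Gamma$-equivariant section $\sigma$ of $V\otimes\tau$ on $\tilde C$. Suppose that $\sigma$ is nonzero on a connected component $C_0$. A nonzero section $s$ of $\tau$ on $C_0$ vanishes nowhere, because some power of it is a nonzero constant. Thus $\sigma|_{C_0}=v\otimes s$ for such an $s$ and some $v\neq0$ in $V$. The inertia group of a horizontal divisor fixes a point of $C_0$. It acts trivially on the fibre of $\tau$ at this point, since $\tau$ comes from $C$. Hence it fixes $v$. So $v\in V^N=0$, a contradiction.
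\end{proof}

In the rest of this subsection and in the next, $A$ is a smooth projective variety, $f\colon X\to A\times\BB$ is a cover and $V$ is a constituent. For Theorem \ref{thm:dec} one may take $A$ to be a point.

\begin{cor}\label{cor:line}
Assume that $D_V$ has positive degree on $\alpha$-lines, and let $\ell$ be a general fibre of $A\times\BB\to A\times\BB_\alpha$. Then $\EE_V|_\ell\cong\bigoplus_i\OO(e_i)$ with all $e_i\geq1$. In particular, $H^1(\ell;\omega_\ell\otimes\EE_V)=0$.
\end{cor}
\begin{proof}
The restriction splits into line bundles by Grothendieck's theorem. The divisor $D_V$ meets every $\alpha$-line, so $\bigoplus_i\OO(-e_i)$ has no sections by Lemma \ref{lem:generic}.
\end{proof}

\subsection{Working in families}

\begin{prop}\label{prop:main}
Assume that $D_V$ has positive degree on $\alpha$-lines. For every $a\in A$, the restriction of $\EE_V\otimes\LL_\alpha^{-1}$ to $\{a\}\times\BB$ is globally generated and has no higher cohomology.
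\end{prop}
\begin{proof}
Set $\MM=\LL_\Delta\otimes\LL_\alpha^{-1}$. This is the pullback of an ample line bundle on $\BB_\alpha$. By Proposition \ref{prop:regular} it suffices to show that
\begin{equation}\label{eq:goal}
H^i(\{a\}\times g\Sigma_w;\,\omega_{g\Sigma_w}\otimes\EE_V\otimes\MM)=0
\end{equation}
for all $i>0$ and all $a$, $g$ and $w$. We fix $w$ and treat all $a$ and $g$ together. Consider the projective variety
\[\Sf=\{(a,gB,y)\in A\times\BB\times\BB \;:\; y\in g\Sigma_w\}\]
with the two maps $u,v\colon\Sf\to A\times\BB$ given by
\[u(a,gB,y)=(a,gB),\qquad v(a,gB,y)=(a,y).\]
Both are Zariski locally trivial fibrations, with fibres $\Sigma_w$ and $\Sigma_{w^{-1}}$ respectively.

Let $\nu\colon Z\to\Sf$ be the pullback of $f$ along $v$. Then $Z$ is a locally trivial fibration over the smooth variety $X$ with fibre $\Sigma_{w^{-1}}$. It is therefore a projective variety with rational singularities. Duality for the finite flat map $\nu$ gives
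\[\nu_*\omega_Z\cong\omega_{\Sf}\otimes v^*(f_*\OO_X)^\vee.\]
Hence $\KK=\omega_\Sf\otimes v^*\EE_V$ is a direct summand of $\nu_*\omega_Z$.

Let $\Sf'$ be the image of $\Sf$ in $A\times\BB\times\BB_\alpha$, and factor $u$ as
\[\Sf\xrightarrow{\ h\ }\Sf'\xrightarrow{\ u'\ }A\times\BB.\]
Since $\nu$ is finite, $R^jh_*\KK$ is a direct summand of $R^j(h\nu)_*\omega_Z$. So both parts of Theorem \ref{thm:kollar} apply to it.

We claim that $R^jh_*\KK=0$ for $j>0$. As this sheaf is torsionfree, it is enough to check this at a general point of $\Sf'$. Theorem \ref{thm:schubert}(4) leaves two cases. If $p_\alpha$ is birational on $\Sigma_w$, then $h$ is birational and the claim follows. Otherwise $h$ is the pullback of the $\PP^1$-bundle $A\times\BB\to A\times\BB_\alpha$ along the surjection $\Sf'\to A\times\BB_\alpha$. Over the smooth locus of $\Sf'$ the sheaf $\KK$ is then locally free. The map $v$ identifies a general fibre of $h$ with a general $\alpha$-line $\ell$, and $\KK$ restricts to $\omega_\ell\otimes\EE_V$ on it. Now the claim follows from Corollary \ref{cor:line}.

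The bundle $v^*\MM$ is the pullback along $h$ of a $u'$-ample line bundle $\MM'$. The claim and Theorem \ref{thm:kollar}(2) give
\[R^iu_*(\KK\otimes v^*\MM)\cong R^iu'_*(h_*\KK\otimes\MM')=0\qquad\text{for all }i>0.\]
Because $u$ is locally trivial, $\KK\otimes v^*\MM$ is flat over $A\times\BB$, and its restriction to the fibre over $(a,gB)$ is the sheaf in \eqref{eq:goal}. Cohomology and base change \cite[Theorem III.12.11]{Ha}, applied by descending induction on $i$, shows that the higher cohomology vanishes on every fibre. This is \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:main}
Let $V$ be a constituent of a cover of $A\times Y_S$, and let $\alpha\in S$ be such that $D_V$ has positive degree on $\alpha$-lines. For every $a\in A$, the restriction of $\EE_V\otimes\LL_\alpha^{-1}$ to $\{a\}\times Y_S$ is globally generated and has no higher cohomology.
\end{cor}
\begin{proof}
Pull the cover back to $A\times\BB$. Pullback along the surjection $\BB\to Y_S$ does not change the cohomology of a vector bundle, and so it also detects global generation.
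\end{proof}

\subsection{Descending the summands}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Let $V$ be a constituent of $f\colon X\to Y_S$. Let $T=T(V)$ be the set of $\alpha\in S$ such that $D_V$ has positive degree on $\alpha$-lines. It is nonempty, since $D_V\neq0$ by Lemma \ref{lem:flat}. By Corollary \ref{cor:main}, the bundle $\EE_V\otimes\LL_\alpha^{-1}$ is globally generated for each $\alpha\in T$. In particular $\EE_V$ is globally generated.

For $\beta\in S\setminus T$, a general $\beta$-line is not contained in $D_V$ and has intersection number $0$ with it. It is thus disjoint from $D_V$, and $\det\EE_V$ has degree $0$ on it by Lemma \ref{lem:flat}. Consequently $\det\EE_V$ is pulled back from $Y_T$.

A globally generated bundle with trivial determinant on a projective variety is trivial: sections that form a basis at one point have a nonzero constant as their determinant. Hence $\EE_V$ is trivial on every fibre of $\pi_T$. By Grauert's theorem, $\EE_V'=\pi_{T*}\EE_V$ is a vector bundle and $\pi_T^*\EE_V'\cong\EE_V$. As in Corollary \ref{cor:main}, global generation descends, so $\EE_V'\otimes\LL_\alpha^{-1}$ is globally generated for $\alpha\in T$.

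Define $\EE_T$ as the sum of the $\EE_V'$ over the terms of \eqref{eq:const} with $T(V)=T$. This gives the decomposition. The tensor product of the bundles $\EE_T\otimes\LL_\alpha^{-1}$ over $\alpha\in T$ is globally generated. So $\Sym^{|T|}\EE_T$ is a quotient of a sum of copies of the ample line bundle $\LL_T$, and $\EE_T$ is ample if it is nonzero.
\end{proof}

\section{Decomposition numbers and ampleness}\label{sec:numbers}
We first make the decomposition explicit and measure how far $\EE_f$ is from being ample. Afterwards we allow an abelian factor in the base.

\subsection{Decomposition numbers}
Let $f\colon X\to Y_S$ be a cover. For $T\subset S$, let $m_T$ be the number of connected components of a general fibre of $X\to Y_T$. Thus $m_\varnothing=1$ and $m_S=d$.

\begin{prop}\label{prop:ranks}
The bundles constructed in Theorem \ref{thm:dec} satisfy
\[m_T=1+\sum_{\varnothing\neq U\subset T}\rk\EE_U\qquad\text{and}\qquad \rk\EE_T=\sum_{U\subset T}(-1)^{|T\setminus U|}m_U.\]
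\end{prop}
\begin{proof}
For a general fibre $C$ of $\pi_T$, the preimage $f^{-1}(C)$ is smooth, so $m_T$ is the dimension of $H^0(C;f_*\OO_X|_C)$. If $T(V)\subset T$, then $\FF_V|_C$ is trivial. Otherwise $D_V$ has positive degree on a line in each fibre of $\pi_T$, and $\FF_V|_C$ has no sections by Lemma \ref{lem:generic}. This proves the first formula. The second follows by M\"obius inversion.
\end{proof}

\begin{example}
Let $X$ be a cover of $\PP^r\times\PP^s$ of degree $d$, and let $m_1$ and $m_2$ count the components of the general fibres over the two factors. Then $\EE_f$ is the sum of an ample bundle of rank $d-m_1-m_2+1$ and of pullbacks of ample bundles of ranks $m_1-1$ and $m_2-1$ from the factors.
\end{example}

Following Sommese \cite{So}, a vector bundle $\EE$ is called \emph{$k$-ample} if some positive power of $\OO_{\PP(\EE)}(1)$ is globally generated and defines a morphism with fibres of dimension at most $k$. The fibre dimension is the same for all globally generated positive powers. Being $0$-ample means being ample, and $k$-ampleness is preserved by finite pullback.

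\begin{cor}\label{cor:kample}
The bundle $\EE_f$ is globally generated, and it is $k$-ample if and only if $k\geq k(f)$.
\end{cor}
\begin{proof}
Global generation follows from Theorem \ref{thm:dec}. By Proposition \ref{prop:ranks}, $k(f)$ is the maximum of $\dim Y_S-\dim Y_T$ over all $T$ with $\EE_T\neq0$.

Let $\lambda=(\lambda_T)$ be a nonzero linear form on $H^0(Y_S;\EE_f)=\bigoplus_TH^0(Y_T;\EE_T)$. The fibre of $\PP(\EE_f)\to\PP(H^0(Y_S;\EE_f))$ over $[\lambda]$ is the set of $y\in Y_S$ such that $\lambda$ factors through evaluation at $y$. Choose $T$ with $\lambda_T\neq0$. For such $y$, the point $\pi_T(y)$ lies in the corresponding set for $\EE_T$ and $\lambda_T$, which is finite because $\EE_T$ is ample. So the fibre has dimension at most $\dim Y_S-\dim Y_T$. Equality holds if $\lambda=\lambda_T$ comes from a linear form on a fibre of $\EE_T$.
\end{proof}

\subsection{Bases with an abelian factor}
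By \cite{BR}, a homogeneous projective variety has the form $Y=A\times Y_S$ with $A$ an abelian variety. Every line bundle on $Y$ is an exterior tensor product. Hence every effective divisor on $Y$ is semiample, since this holds on both factors. In particular, an effective divisor containing an ample one is ample.

\begin{prop}\label{prop:abelian}
Let $V$ be a constituent of a cover $f\colon X\to Y=A\times Y_S$. Then $\EE_V$ is ample if and only if $D_V$ is ample.
\end{prop}
\begin{proof}
If the semiample divisor $D_V$ is not ample, it has degree $0$ on some curve. A general translate of this curve is disjoint from $D_V$, so $\EE_V$ is not ample by Lemma \ref{lem:flat}.

Now let $D_V$ be ample. Put $\NN=\LL_\alpha$ for some $\alpha\in S$, or $\NN=\OO$ if $S$ is empty. Let $\WW$ be the direct image of $\EE_V\otimes\NN^{-1}$ on $A$. By Corollary \ref{cor:main}, the higher direct images vanish, $\WW$ is a vector bundle whose formation commutes with base change, and
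\begin{equation}\label{eq:onto}
\WW\boxtimes\NN\longrightarrow\EE_V
\end{equation}
is surjective. If $S$ is empty, these statements are trivial. We will show that $\WW$ is ample.

The line bundle $\MM=\omega_{Y_S}^{-1}\otimes\NN^{-1}$ is ample and globally generated on $Y_S$. The bundle $\EE_V\otimes\NN^{-1}\cong\omega_Y\otimes\EE_V\otimes\MM$ is a summand of $f_*(\omega_X\otimes\MM)$. Let $Z$ be the double cover of $X$ branched along a general member of $|f^*\MM^{\otimes2}|$, or let $Z=X$ if $S$ is empty. Then $Z$ is smooth and $\WW$ is a summand of the direct image of $\omega_Z$ on $A$. By Theorem \ref{thm:cj} and the Krull--Schmidt theorem \cite{At}, every indecomposable summand $\WW'$ of $\WW$ is a summand of one of the sheaves $q^*\GG\otimes\tau$. If $A'=\ker q$ is zero, then $\WW'$ is ample.

Suppose that $m=\dim A'>0$, and let $C\subset A$ be a general coset of $A'$. Then $\WW'\otimes\tau^{-1}$ is trivial of positive rank on $C$. With $\KK=\omega_{C\times Y_S}\otimes\EE_V\otimes\tau^{-1}$ we obtain
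\[H^m(C\times Y_S;\KK\otimes\MM)\cong H^m(C;\WW\otimes\tau^{-1})\neq0.\]
The scheme $f^{-1}(C\times Y_S)$ is smooth. Its \'etale cover defined by $\tau$ is finite and flat over $C\times Y_S$, and the direct image of its canonical bundle contains $\KK$ as a summand. We apply Theorem \ref{thm:kollar} to each component of this cover and its map to $Y_S$. Writing $b\colon C\times Y_S\to Y_S$ for the projection, we find that $R^mb_*\KK$ is torsionfree and that
\[H^m(C\times Y_S;\KK\otimes\MM)\cong H^0(Y_S;R^mb_*\KK\otimes\MM).\]
At a general point $y$, the fibre of $R^mb_*\KK$ is Serre dual to $H^0(C\times\{y\};\FF_V\otimes\tau)$. The ample divisor $D_V$ dominates $(A/A')\times Y_S$, so this group vanishes by Lemma \ref{lem:generic}. Hence $R^mb_*\KK=0$, a contradiction.

Thus $\WW$ is ample, which finishes the proof if $S$ is empty. Otherwise write $\WW_\alpha$ for the bundle belonging to $\alpha\in S$. The tensor product of the surjections \eqref{eq:onto} exhibits $\Sym^{|S|}\EE_V$ as a quotient of the ample bundle $(\bigotimes_{\alpha}\WW_\alpha)\boxtimes\LL_S$. So $\EE_V$ is ample.
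\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By \eqref{eq:const} and Proposition \ref{prop:abelian}, $\EE_f$ is ample if and only if $D_V$ is ample for every constituent $V$. The intermediate varieties in question are the quotients $\tilde X/H'$ with $H\subset H'\subsetneq\Gamma$.

For such an $H'$, the representation $\C[\Gamma/H']$ is a summand of $\C[\Gamma/H]$ and contains some constituent $V$. The branch divisor of $\tilde X/H'$ contains $D_V$ and is therefore ample if $D_V$ is.

Conversely, let $V$ be a constituent with kernel $K$. It has a nonzero $H$-fixed vector, so $H'=KH$ is a proper subgroup of $\Gamma$. The branch divisor of $\tilde X/H'$ is contained in that of $\tilde X/K$, which is $D_V$. If the former is ample, so is $D_V$.
\end{proof}

\section{Applications to the topology of covers}\label{sec:top}
That positivity of $\EE_f$ yields theorems of Barth type is due to Lazarsfeld \cite{La}; see also \cite{KM}. We include a proof with integral coefficients, based on Sommese's argument for zero loci of sections \cite{So}. Together with Corollary \ref{cor:kample}, it proves Theorem \ref{thm:barth}.

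\begin{prop}
Let $f\colon X\to Y$ be a cover of degree $d$ and dimension $n$ such that $\EE_f$ is $k$-ample. Then $f^*\colon H^i(Y;\Z)\to H^i(X;\Z)$ is an isomorphism for $i\leq n+1-d-k$.
\end{prop}
\begin{proof}
Put $e=d-1$ and $r=n-e-k$. Let $X^{[m]}$ be the $m$-fold fibre product of $X$ over $Y$. It has pure dimension $n$ and is the preimage in $X^m$ of the diagonal of $Y^m$. Hence it is a local complete intersection.

The surjection $\Sym\EE_f^\vee\to f_*\OO_X$ gives an embedding $\iota$ of $X$ into the total space of $\EE_f$. For $m\geq2$, let $\EE$ be the pullback of $\EE_f$ to $X^{[m]}$. The section $s=\iota(x_1)-\iota(x_2)$ of $\EE$ has zero set $\{x_1=x_2\}\cong X^{[m-1]}$. Let $U\subset\PP(\EE)$ be the locus where the induced section of $\OO(1)$ is nonzero. It is an $\mathbb A^{e-1}$-bundle over $X^{[m]}\setminus X^{[m-1]}$, and so it is a local complete intersection of dimension $n+e-1$. By $k$-ampleness, $U$ has a proper map to an affine space with fibres of dimension at most $k$.

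For any field $F$, the shifted constant sheaf $F_U[n+e-1]$ is perverse \cite[Theorem 5.1.20]{Di}. Its direct image on the affine space lies in perverse degrees $\geq-k$. Artin vanishing thus gives $H^j_c(U;F)=0$ for $j<n+e-1-k$ \cite[Sections 4.1 and 4.2]{BBD}. Therefore
\[H^i(X^{[m]},X^{[m-1]};F)\cong H_c^{i+2e-2}(U;F)=0\qquad\text{for }i\leq r.\]
As this holds for all fields, it holds with integral coefficients. By induction on $m$, the restriction $H^i(X^{[m]};\Z)\to H^i(X;\Z)$ to the diagonal is injective for $i\leq r$. It is also surjective, because the diagonal is a retract.

Since $f$ is proper and surjective, there is a descent spectral sequence \cite[Section 5.3]{Del}
\[E_1^{p,i}=H^i(X^{[p+1]};\Z)\Rightarrow H^{p+i}(Y;\Z).\]
We have shown that its rows with $i\leq r$ come from constant cosimplicial groups. For these rows, $E_2^{0,i}=H^i(X;\Z)$ and $E_2^{p,i}=0$ if $p>0$. The edge map $f^*$ is thus an isomorphism for $i\leq r$.
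\end{proof}

\begin{cor}
Let $f\colon X\to Y$ be a cover of degree $d$ of a rational homogeneous space of dimension $n$. If $d\leq n-1-k(f)$, then $f^*\colon\Pic(Y)\to\Pic(X)$ is an isomorphism.
\end{cor}
\begin{proof}
Theorem \ref{thm:barth} gives $H^1(X;\Z)=0$, so $\Pic(X)$ embeds into $H^2(X;\Z)$. It also shows that $f^*$ identifies the latter group with $H^2(Y;\Z)=\Pic(Y)$.
\end{proof}

\begin{example}
The term $k(f)$ in Theorem \ref{thm:barth} is necessary. Let $C$ be a hyperelliptic curve and consider the double cover $C\times\PP^{n-1}\to\PP^1\times\PP^{n-1}$. Here $k(f)=n-1$, so the theorem applies only to $H^0$, and the map on $H^1$ is indeed not surjective.
\end{example}

\end{document}
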